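\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\ad}{{\rm ad}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theorem}[equation]{Theorem}

\begin{document}
\title{Which manifolds can be discretized\\ with curvature bounded below?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed Riemannian manifold has a consistent discretization of bounded geometry with Bakry--\'Emery curvature bounded below if and only if it admits an integral affine structure. On every other closed manifold, in particular whenever the Ricci curvature is positive, every such discretization of mesh size $h$ has curvature below $-c/h^2$ at some vertex.

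If the degree may grow, the obstruction disappears, even for unweighted graphs and with the dimension under control. Every compact $RCD(K,N)$ space is a limit of finite simple regular graphs with curvature at least $K-o(1)$ and dimension $N+15$. As an application, the volume doubling constant of a non-negatively curved regular graph cannot be bounded in terms of its dimension, even at large radii.
\end{abstract}

\section{Introduction and main ideas}

Li and Yau \cite{LiYau} showed that on a closed $n$-dimensional manifold with non-negative Ricci curvature, positive solutions of the heat equation satisfy
\begin{equation}\label{eq:ly}
|\nabla\log u|^2-\partial_t\log u\le\frac n{2t}.
\end{equation}
Curvature enters their proof only through the curvature-dimension inequality $CD(n,K)$ of Bakry and \'Emery \cite{BakEm}, which also makes sense on graphs. Bauer, Horn, Lin, Lippner, Mangoubi and Yau \cite{B} obtained a discrete form of \eqref{eq:ly} under a stronger condition $CDE(n,K)$. Much of the Li--Yau theory has since been established on graphs of bounded degree under $CD(n,K)$ itself.

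The model examples of this theory are lattices. It is natural to ask whether it also covers the objects it was made to imitate: \emph{can a manifold be approximated by graphs that keep a lower curvature bound?} We answer this question, and the answer depends on the degree.

First, for quasi-uniform meshes of bounded degree there is a topological obstruction. A lower curvature bound can be kept if and only if the manifold admits an integral affine structure (Theorem~\ref{thm:A}). The Riemannian metric plays no role. Every metric on a torus can be discretized in this way. The round sphere cannot, however the points and the weights are chosen.

Second, if the degree may tend to infinity, then every closed manifold can be discretized, and so can every compact $RCD(K,N)$ space (Theorem~\ref{thm:B}). The graphs are simple, regular and unweighted. Their curvature bound tends to $K$, and their dimension is $N+15$.

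\subsection{Bounded degree: curvature forces a crystal}

Magnify a mesh until its edges have length of order one. In the limit the curvature is non-negative, and the coordinates become harmonic functions $u$ with constant gradient. As in the splitting theorem, $u$ is then a null vector of the form $\Gamma_2$. On a graph this says that
\[ [\Delta,[\Delta,u]]=0, \]
where $u$ acts by multiplication. Hence $[\Delta,\cdot]$ is locally nilpotent on the algebra generated by $\Delta$ and the coordinates. We deduce that all moments of a step of the random walk are polyharmonic, and therefore constant. So the same steps are available at every vertex, and the vertices fill a lattice. A mesh that is close to a lattice everywhere defines an integral affine structure.

\subsection{Unbounded degree: passing to the resolvent}

In the other direction, we replace the Laplacian by the jump operator $\tau^{-1}((I-\tau\Delta)^{-1}-I)$. An exact identity for its $\Gamma_2$ shows that, as $\tau\to0$, this keeps the curvature bound and raises the dimension by at most $10$. We then remove the long jumps and pass to a finite weighted graph. Finally we remove the weights, by replacing each vertex with a very large, almost complete graph. The positive curvature of these fibers absorbs all errors and costs four more dimensions.

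\subsection{Background on discrete curvature and discretization}

Volume doubling and Gaussian bounds were proved under a variant of $CDE(n,0)$ in \cite{HLLY}. M\"unch \cite{Mun} proved doubling under $CD(n,0)$; see also \cite{RP}. Guo, Huang and Huang \cite{GHH} obtained doubling and the Poincar\'e inequality under $CD(\infty,0)$. Ding, Liu and Zhou \cite{DLZ} treated weighted graphs and proved a Li--Yau estimate. The constants in these results depend on the degree or on the smallest weight. Corollary~\ref{cor:doubling} shows that this is unavoidable for doubling.

Graph Laplacians approximating a manifold have been studied extensively, see for instance \cite{BIK}. For Ollivier's curvature, convergence on geometric graphs of growing degree was proved in \cite{vdH,GTW}. Those results concern a different notion of curvature, and give no dimension bound.

Several of our tools have a history. Harmonic functions with constant gradient on non-negatively curved graphs are used in \cite{HM,DLZ}. The commutator argument is in the spirit of the Kleinecke--Shirokov theorem \cite{Kle}. It is known that subordination preserves the dimension-free condition $\Gamma_2\ge0$ (cf.\ \cite{JM}), but it can destroy every dimension bound \cite{SWZ}. The removal of long jumps adapts the IMS localization formula \cite{CFKS}.

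\vspace{2ex}
\textbf{Organization of the paper.} Section~\ref{sec:setup} defines discretizations, and Section~\ref{sec:cd} collects what we need about curvature. Section~\ref{sec:bounded} treats bounded degree and Section~\ref{sec:unbounded} unbounded degree. These two sections are independent. Section~\ref{sec:app} contains examples and applications.

\section{Setup and notations}\label{sec:setup}

A graph is a finite or countable set $V$ with rates $q(x,y)\ge0$. For each $x$ only finitely many rates are non-zero, and $\deg(x)=\sum_yq(x,y)$ is bounded. We put
\[ \Delta f(x)=\sum_yq(x,y)(f(y)-f(x)),\qquad P_t=e^{t\Delta}. \]
In the notation of \cite{B}, $q(x,y)=w_{xy}/\mu(x)$. As in that paper, the weights need not be symmetric. If they are, the graph is \emph{reversible}. It is \emph{connected} if every vertex can be reached from every other by steps of positive rate.

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $N$.

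\begin{definition}
A \emph{discretization} of $M$ is a sequence of finite graphs $G_j=(V_j,q_j)$ with maps $\iota_j:V_j\to M$ such that, for every smooth $f$,
\begin{equation}\label{eq:cons}
\max_{V_j}\big|\Delta_j(f\circ\iota_j)-(\Delta_Mf)\circ\iota_j\big|\longrightarrow0 .
\end{equation}
We usually omit $\iota_j$ from the notation. The discretization has \emph{bounded geometry}, with mesh size $h_j\to0$, if for some constant $\Lambda$:
\begin{enumerate}
\item[(B1)] every ball of radius $h_j$ contains at least one and at most $\Lambda$ vertices;
\item[(B2)] $q_j(x,y)\le\Lambda h_j^{-2}$, and $q_j(x,y)=0$ if $d(x,y)>\Lambda h_j$;
\item[(B3)] if $d(x,y)\le3h_j$, then $y$ can be reached from $x$ in at most $\Lambda$ steps, each of rate at least $h_j^{-2}/\Lambda$.
\end{enumerate}
\end{definition}

\begin{remark}
Every $M$ has discretizations of bounded geometry, by the classical construction of positive difference schemes \cite{MW}. Take a maximal $h$-separated set, and give rate $\epsilon h^{-2}$ to all pairs at distance at most $3h$. Let $v$ run over the normal coordinates at $x$, divided by $h$, of the vertices in $B(x,Lh)$. For large fixed $L$, the convex cone generated by the pairs $(v,v\otimes v)$ contains a fixed neighborhood of $(0,2I)$, with bounded coefficients. So for small $\epsilon$ we can add rates that make the first moment of a step equal to $0$ and the second equal to $2I$. Taylor's formula gives \eqref{eq:cons}.
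\end{remark}

\begin{definition}
An \emph{integral affine structure} on $M$ is a smooth atlas whose transition maps are locally given by elements of $GL(N,\Z)\ltimes\R^N$.
\end{definition}

The letters $c,C$ denote positive constants that may change from line to line.

\section{Curvature-dimension inequalities}\label{sec:cd}

As usual, $2\Gamma(f,g)=\Delta(fg)-f\Delta g-g\Delta f$ and
$2\Gamma_2(f,g)=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(g,\Delta f)$.
A repeated argument is written once.

\begin{definition}
A graph satisfies $CD(n,K)$, where $n\le\infty$, if for all $f$
\[ \Gamma_2(f)\ge\tfrac1n(\Delta f)^2+K\Gamma(f). \]
\end{definition}

For graphs we write the dimension first, following \cite{B}. Multiplying all rates by $t$ turns $CD(n,K)$ into $CD(n,tK)$. The condition $CDE(n,K)$ implies $CD(n,K)$, as one sees by applying it to $C\pm f$ and letting $C\to\infty$ (cf.\ \cite{DLZ}). Our obstruction therefore applies to $CDE$ as well.

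Expanding the definition as in \cite{LinYau} gives
\begin{align}
4\Gamma_2(f)(x)={}&\sum_{y,z}q(x,y)q(y,z)\big(f(z)-2f(y)+f(x)\big)^2\nonumber\\
&-\sum_yq(x,y)\big(\deg(x)+\deg(y)\big)\big(f(y)-f(x)\big)^2+2(\Delta f(x))^2.\label{eq:g2}
\end{align}
Diagonal rates $q(x,x)$ are allowed here, and the same formula holds for integral kernels. We write $\Gamma_2^\flat(f)(x)$ for the smaller quantity obtained by keeping, in the first sum, only the terms with $z=x$ or $q(x,z)>0$.

Under $CD(\infty,0)$, differentiating $P_s\Gamma(P_{t-s}f)$ and $P_s(P_{t-s}f)^2$ in $s$ gives the standard bound
\begin{equation}\label{eq:revP}
2t\,\Gamma(P_tf)\le\|f\|_\infty^2 .
\end{equation}
Reversibility is not needed for this.

\section{Discretizations of bounded degree}\label{sec:bounded}

\begin{theorem}\label{thm:A}
For a closed connected Riemannian manifold $M$ the following are equivalent.
\begin{enumerate}
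\item[(i)] $M$ has a reversible discretization of bounded geometry that satisfies $CD(n,K)$, with $n<\infty$ and $K\in\R$ independent of $j$.
\item[(ii)] $M$ has a discretization of bounded geometry in which $G_j$ satisfies $CD(\infty,-\epsilon_jh_j^{-2})$, with $\epsilon_j\to0$.
\item[(iii)] $M$ admits an integral affine structure.
\end{enumerate}
\end{theorem}

By \eqref{eq:g2}, a discretization of bounded geometry always satisfies $CD(\infty,-Ch_j^{-2})$. Thus (ii) only asks for some improvement on the trivial order of magnitude. Clearly (i) implies (ii).

\subsection{Crystallization}

\begin{lemma}\label{lem:crystal}
Let $G$ be a connected graph satisfying $CD(\infty,0)$. Let $u=(u^1,\dots,u^N):V\to\R^N$ have bounded differences along edges. Suppose that $\Delta u^a=0$ and that $\Gamma(u^a)$ is constant, for each $a$. Then the measure
\[ \nu_x=\sum_{y:\,u(y)\ne u(x)}q(x,y)\,\delta_{u(y)-u(x)} \]
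does not depend on $x$, and $u(V)$ is a coset of a subgroup of $\R^N$.
\end{lemma}

\begin{proof}
The hypotheses give $\Gamma_2(u^a)=0$. Since $\Gamma_2$ is non-negative at each vertex, $\Gamma_2(u^a,f)=0$ for all $f$. Let $U^a$ be multiplication by $u^a$, and let $\ad(T)=\Delta T-T\Delta$ for operators $T$ on $\R^V$. Then
\[ \ad(U^a)f=2\Gamma(u^a,f),\qquad \ad^2(U^a)f=4\Gamma_2(u^a,f)=0 . \]
As $\ad$ is a derivation, the operators annihilated by some power of $\ad$ form an algebra. This algebra contains $\Delta$ and the $U^a$. Hence, for every multi-index $\alpha\neq0$, it contains the iterated commutator
\[ T_\alpha f(x)=\sum_yq(x,y)\big(u(y)-u(x)\big)^\alpha f(y). \]
Let $m_\alpha=T_\alpha1$. This is a bounded function, and $m_\alpha(x)$ is a moment of $\nu_x$. Since $\Delta1=0$, we have $\Delta^im_\alpha=\ad^i(T_\alpha)1=0$ for large $i$. So $P_tm_\alpha$ is a bounded polynomial in $t$, and $P_tm_\alpha=m_\alpha$. Letting $t\to\infty$ in \eqref{eq:revP} gives $\Gamma(m_\alpha)=0$, so $m_\alpha$ is constant. These moments determine a finitely supported measure on $\R^N\setminus\{0\}$. Hence $\nu_x=\nu$ does not depend on $x$.

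By connectedness, $u(V)-u(x)$ is the monoid generated by the support of $\nu$. It is a group, because after any step one can return to the starting vertex.
\end{proof}

\begin{lemma}\label{lem:local}
Let $G_j$ be as in (ii). There is $C_0=C_0(N,\Lambda)$ with the following property. Put $R=C_0+20$, let $\epsilon>0$, let $j$ be large, and write $h=h_j$. Then for every vertex $x$ there are a linear map $A_x:T_xM\to\R^N$ with $\|A_x^{\pm1}\|\le C_0$, and a $\Z^N$-valued function $\theta_x$ on the vertices in $B(x,Rh)$, such that
\[ \big|\theta_x(y)-h^{-1}A_x\exp_x^{-1}y\big|\le\epsilon . \]
Moreover, $\theta_x$ takes each of the values $0,e_1,\dots,e_N$ in $B(x,(C_0+1)h)$.
\end{lemma}

\begin{proof}
It suffices to show that every sequence $x_j\in V_j$ has a subsequence along which the conclusion holds. Assume $x_j\to p$, let $\varphi$ be normal coordinates at $p$, and put $u_j=(\varphi-\varphi(x_j))/h_j$. Number the vertices in order of their distance from $x_j$. By (B1) and (B2) we may assume that the values of $u_j$ and the rates $h_j^2q_j$ converge. We obtain a countable graph $(V,q)$ and a map $u:V\to\R^N$ with bounded differences along edges and with $0\in u(V)$.

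This graph is connected by (B1) and (B3). It satisfies $CD(\infty,0)$, because \eqref{eq:g2} is a polynomial in finitely many rates. Apply \eqref{eq:cons} to $\varphi^a$ and $(\varphi^a)^2$, extended smoothly to $M$. At each numbered vertex we get
\[ h_j^2\Delta_ju_j^a=h_j\Delta_j\varphi^a\to0,\qquad h_j^2\Gamma_j(u_j^a)=\Gamma_j(\varphi^a)\to1 . \]
By Lemma~\ref{lem:crystal}, $u(V)$ is a subgroup. By (B1) it meets every closed unit ball and has at most $\Lambda$ points in any ball of radius $1/2$. So it is a lattice $A^{-1}\Z^N$, with $\|A^{\pm1}\|$ bounded in terms of $N$ and $\Lambda$. Take $\theta_{x_j}=Au$ and $A_{x_j}=A\,d\varphi_{x_j}$.
\end{proof}

\begin{proof}[Proof of (ii)$\Rightarrow$(iii)]
We use Lemma~\ref{lem:local} with $\epsilon$ small and $j$ large. The constants below do not depend on $\epsilon$ or $j$.

Let $x,x'$ be vertices with $d(x,x')\le4h$. On the ball of radius $Rh$, the map $\exp_{x'}^{-1}\circ\exp_x$ is within $o(h)$ of a Euclidean isometry. Hence there is a real affine map $F$ with $|\theta_{x'}-F\theta_x|\le C\epsilon$ on $B(x,(R-4)h)$. It sends $0,e_1,\dots,e_N$ to within $C\epsilon$ of $\Z^N$. Rounding these values gives an integer affine map $\gamma$ with $|\theta_{x'}-\gamma\theta_x|\le C\epsilon<1$. Thus
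\begin{equation}\label{eq:trans}
\theta_{x'}=\gamma\theta_x\quad\text{on }B(x,(R-4)h).
\end{equation}
Exchanging $x$ and $x'$ gives an integer affine map $\gamma'$ such that $\gamma'\gamma$ fixes $0,e_1,\dots,e_N$. So $\gamma\in GL(N,\Z)\ltimes\Z^N$.

We now smooth the $\theta_x$ without disturbing \eqref{eq:trans}. Fix a smooth $\psi\ge0$ that equals $1$ on $[0,5]$ and vanishes on $[6,\infty)$. For $p\in M$ put $v_y=h^{-1}\exp_p^{-1}y$. Given a function $\theta$ on the vertices near $p$, let $S\theta(p)$ be the value at $0$ of the affine function $l$ on $T_pM$ that minimizes
\[ \sum_y\psi(|v_y|)\,|\theta(y)-l(v_y)|^2 . \]
By (B1) this least squares problem is uniformly non-degenerate. So $S\theta$ is smooth, and its $C^1$ norm in the metric $h^{-2}g$ is at most $C\max|\theta|$. The operator $S$ is linear and preserves constants. In Euclidean space it reproduces affine functions, and the metrics $h^{-2}g$ converge smoothly to the Euclidean one in normal coordinates.

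It follows that on $B(x,2h)$ the map $S\theta_x$ is within $C\epsilon+o(1)$ of $h^{-1}A_x\exp_x^{-1}$ in this $C^1$ norm. Hence it is a chart. These charts cover $M$, and \eqref{eq:trans} gives $S\theta_{x'}=\gamma S\theta_x$ on overlaps.
\end{proof}

\begin{remark}
On surfaces much less than \eqref{eq:cons} is needed. Suppose $N=2$ and the graphs are reversible with $\max\mu\le\Lambda\min\mu$. Then it is enough that $h_j\Delta_jf\to0$ uniformly for smooth $f$. Indeed, this gives $\Delta u^a=0$ in Lemma~\ref{lem:local}, so $\Gamma(u^a)$ is bounded and subharmonic. The limit graph has quadratic volume growth and is therefore recurrent. So $\Gamma(u^a)$ is constant, and the proof goes through.
\end{remark}

\subsection{Integral affine manifolds}

\begin{proof}[Proof of (iii)$\Rightarrow$(i)]
\emph{The vertices.} Fix the linear part of the holonomy. The possible translation parts are the solutions of finitely many integer linear equations, given by a presentation of $\pi_1(M)$. So rational ones are dense. By the Ehresmann--Thurston theorem \cite{Gold}, every homomorphism close enough to the holonomy of an affine structure on a closed manifold is again such a holonomy. We may therefore assume that all transition maps lie in $GL(N,\Z)\ltimes\frac1{j_0}\Z^N$ for some integer $j_0$. For $h=1/(jj_0)$, let $V_j$ be the set of points with coordinates in $h\Z^N$.

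\emph{The weights.} The charts define a lattice $\mathcal L_p\subset T_pM$. They also define a volume, and we let $\sigma$ be the density of the Riemannian volume with respect to it. Choose $L$ so large that the following hold at every $p$.
\begin{itemize}
\item The tensor $g_p^{-1}$ is interior to the convex cone generated by $s\otimes s$, where $s\in\mathcal L_p$ and $|s|<L$.
\item The set $S_0=\{s\in\mathcal L_p:0<|s|\le0.9L\}$ generates $\mathcal L_p$, and $S_0+S_0$ contains $S=\{s\in\mathcal L_p:0<|s|\le1.1L\}$.
\end{itemize}
Let $\psi\ge0$ be smooth and positive exactly on $(-\infty,1)$. On symmetric bilinear forms $B$, the function
\[ \sum_{s\in\mathcal L_p\setminus0}\psi(|s|^2/L^2)^2e^{2B(s,s)}-4\,{\rm tr}_gB \]
is proper and has positive definite Hessian. So its minimizer $B_p$ depends smoothly on $p$. The smooth functions $a(p,s)=\psi(|s|^2/L^2)e^{B_p(s,s)}$ are even in $s$ and satisfy $\sum_sa(p,s)^2s\otimes s=2g_p^{-1}$. Give the step from $y$ to $y+hs$ the rate $h^{-2}q_s(y)$, where
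\[ q_s(y)=\frac{\sigma(y+hs/2)}{\sigma(y)}\,a(y+hs/2,s)^2 . \]
This graph is reversible with $\mu=\sigma$. It has bounded geometry, with mesh size a fixed multiple of $h$. By Taylor's formula,
\[ \Delta_jf=\frac1{2\sigma}\sum_s\partial_s(\sigma a^2\partial_sf)+O(h)=\Delta_Mf+O(h). \]

\emph{The curvature.} We show that the rates $q_s$ satisfy $CD(n,-Ch^2)$. Fix a vertex $x$, and take $S_0$ and $S$ at $x$. For small $h$, all steps from $x$ and from its neighbors lie in $S$. Let $f(x)=0$. Write $f_s=f(x+hs)$ and, for $s,t\in S$,
\begin{gather*}
E_{st}=f_{s+t}-f_s-f_t,\qquad b_{st}=\sqrt{q_s(x)q_t(x+hs)},\\
\delta_{st}=q_t(x+hs)-q_t(x),\qquad \EE=\sum_{s,t}b_{st}^2E_{st}^2,\qquad F=\max_{t\in S}|f_t| .
\end{gather*}
Substituting $f_{s+t}-2f_s=E_{st}+f_t-f_s$ in \eqref{eq:g2} gives
\begin{equation}\label{eq:lat}
4\Gamma_2(f)(x)=\EE+\sum_{s,t}(b_{st}^2-b_{ts}^2)E_{st}(f_t-f_s)+\sum_{s,t}q_s(x)\delta_{st}(f_t^2-2f_sf_t).
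\end{equation}
We have $b_{st}\ge c$ on $S_0\times S_0$. Since $f_t+f_{-t}=-E_{t,-t}$ and $S\subset S_0+S_0$, it follows that
\[ |f_t+f_{-t}|\le C\sqrt\EE\quad(t\in S),\qquad F^2\le C(\Gamma(f)+\EE). \]
The functions $\sqrt{q_t}$ are smooth uniformly in $h$, and $q_t-q_{-t}=O(h)$ in $C^1$. Hence $b_{st}-b_{ts}$ and $\delta_{st}$ are $O(h)$, while $\delta_{st}-\delta_{s,-t}$ and $\sum_sq_s(x)\delta_{st}$ are $O(h^2)$. Pairing $t$ with $-t$ in the term $f_sf_t$, we see that both sums in \eqref{eq:lat} are $O(hF\sqrt\EE+h^2F^2)$. In the same way $|\Delta f|\le C\sqrt\EE+ChF$. For small $h$ we conclude that
\[ 4\Gamma_2(f)\ge\tfrac12\EE-Ch^2\Gamma(f)\ge c(\Delta f)^2-Ch^2\Gamma(f).\qedhere \]
\end{proof}

\section{Discretizations of unbounded degree}\label{sec:unbounded}

In this section $(X,d,m)$ is a compact $RCD(K,N)$ space with $1\le N<\infty$. We assume that $X$ is not a point and that $m$ is a probability measure of full support. Closed $N$-manifolds with ${\rm Ric}\ge K$ are the main examples. For a continuous function $\lambda>0$, let $d_\lambda$ be the length metric with line element $ds/\lambda$. Thus $d_1=d$.

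\begin{theorem}\label{thm:B}
For every continuous $\lambda>0$ on $X$ there are finite connected simple regular graphs $G_j$, maps $\iota_j:V_j\to X$, and positive numbers $c_j$ and $\delta_j\to0$ with the following properties. Give every edge of $G_j$ the rate $c_j$.
\begin{enumerate}
\item[(i)] $G_j$ satisfies $CD(N+15,K_j)$, where $K_j\to K$.
\item[(ii)] The convergence \eqref{eq:cons} holds for every Lipschitz $f\in D(\Delta_X)$ such that $\Delta_Xf$ is continuous.
\item[(iii)] The images of the normalized counting measures converge weakly to $m$, and the graph distances satisfy $\delta_j{\rm dist}_j(x,y)-d_\lambda(\iota_jx,\iota_jy)\to0$ uniformly.
\end{enumerate}
In particular, for $\lambda=1$ the rescaled graphs converge to $X$ in the measured Gromov--Hausdorff sense.
\end{theorem}

\subsection{Preliminaries}

Write $\vol(x,r)=m(B(x,r))$. Apart from the Leibniz rule and integration by parts, we use the following facts about $X$.
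\begin{enumerate}
\item[(R1)] $X$ is geodesic, $m$ has no atoms, and $\vol(x,r)\le C(r/s)^N\vol(x,s)$ for $s\le r$ \cite{Stu}.
\item[(R2)] Let $h\in D(\Delta_X)$ with $\Delta_Xh\in W^{1,2}$, and let $0\le\phi\in D(\Delta_X)$ with $\phi$ and $\Delta_X\phi$ bounded. Then, by \cite{EKS},
\[ \int\tfrac12\Delta_X\phi\,|\nabla h|^2-\phi\langle\nabla h,\nabla\Delta_Xh\rangle\ge\int\phi\Big(K|\nabla h|^2+\tfrac1N(\Delta_Xh)^2\Big). \]
\item[(R3)] The heat kernel $p_t$ is symmetric and continuous, and has mass one. By \cite{JLZ}, for every $\epsilon\in(0,1)$ there is $C$ such that, with $d=d(x,y)$,
\[ C^{-1}e^{-\frac{d^2}{(4-\epsilon)t}-Ct}\le\vol(x,\sqrt t)\,p_t(x,y)\le Ce^{-\frac{d^2}{(4+\epsilon)t}+Ct}. \]
\end{enumerate}

Let $\tau>0$ be small. \emph{From now on we replace $d$ by $d/\sqrt\tau$.} The Laplacian becomes $\tau\Delta_X$, the curvature bound becomes $\kappa=\tau K$, and the terms $Ct$ in (R3) become $C\tau t$. Constants do not depend on $\tau$ unless we say so, and all estimates are uniform in the points involved. Let $Q=(I-\tau\Delta_X)^{-1}$. This is a Markov operator with the symmetric kernel
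\[ Q(x,y)=\int_0^\infty e^{-t}p_t(x,y)\,dt, \]
where $p_t$ now denotes the rescaled heat kernel.

\begin{lemma}\label{lem:Q}
For small $\tau$ the following hold.
\begin{enumerate}
\item[(a)] The kernel is positive and continuous off the diagonal. For fixed $\tau$, the quantity $\alpha(s)=\sup_{x,y}\int_{B(x,s)}Q(y,z)\,dz$ tends to $0$ with $s$. In particular $Q$ preserves continuity.
\item[(b)] With $d=d(x,y)$, the product $\vol(x,1)Q(x,y)$ is at least $ce^{-1.05d}$, and is at most $Ce^{-0.9d}$ if $d\ge1$. In particular $\int Q(x,y)e^{d(x,y)/2}dy\le C$.
\item[(c)] There is a constant $R_0$ such that, if $d=d(x,z)\ge R_0$, then
\[ \int_{B(x,0.9d)\cap B(z,0.9d)}Q(x,y)Q(y,z)\,dy\ge128\,Q(x,z). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity and continuity follow from (R3). The times $t\le t_0$ contribute mass at most $t_0$, and the other times contribute a bounded kernel. This gives (a).

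For (b), note that $t+d^2/(4t)$ has minimum $d$, attained at $t=d/2$. By (R1), ratios of volumes contribute only polynomial factors. So (R3) with small $\epsilon$ gives the upper bound. Integrating over $t\in[d/2+1,d/2+2]$ gives the lower bound.

For (c), let $Y$ be the domain of integration, and let $s+t=T$ with $s,t\le0.55\,T$. Then
\[ \int_Yp_s(x,y)p_t(y,z)\,dy\ge p_T(x,z)-\sup_{d(x,y)\ge0.9d}p_s(x,y)-\sup_{d(z,y)\ge0.9d}p_t(z,y). \]
Multiply by $e^{-T}$ and integrate over these $s,t$. Since $0.81/0.55>1.2^2$, the argument for (b) shows that the two suprema contribute at most $Ce^{-1.1d}/\vol(x,1)$. The first term contributes
\[ \frac1{10}\int_0^\infty Te^{-T}p_T(x,z)\,dT\ge200\,Q(x,z)-\frac{Ce^{-cd^2}}{\vol(x,1)}, \]
where we used (R3) for $T\le2000$. By the lower bound in (b), both errors are negligible for large $d$.
\end{proof}

\subsection{The curvature of the resolvent}

Fix $n=N+10.5$. For a point $x$, a kernel $k$ and a set $\Omega$, define a quadratic form on bounded Borel functions by
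\begin{align*}
\BB_{k,\Omega}(f)={}&\iint_{X\times\Omega}k(x,y)k(y,z)\big(f(z)-2f(y)\big)^2dy\,dz\\
&-2\int k(x,y)f(y)^2dy+\Big(2-\frac4n\Big)\Big(\int k(x,y)f(y)\,dy\Big)^2 .
\end{align*}

\begin{prop}\label{prop:yosida}
$\BB_{Q,X}(f)\ge(2\kappa-C\tau^{3/2})\int Q(x,y)f(y)^2dy$.
\end{prop}

\begin{proof}
In this proof $\Gamma$ and $\Gamma_2$ refer to the operator $Q-I$. Since $m$ has no atoms, we may assume by density that $f$ is continuous and $f(x)=0$. By \eqref{eq:g2} the claim is then the inequality $CD(n,\kappa-C\tau^{3/2})$ for $f$ at $x$. Both sides of that inequality are continuous functions on $X$, so it suffices to prove it almost everywhere. Put
\[ g=Qf,\quad h=Qg,\quad a=g-f,\quad b=h-g=Qa,\quad \eta=a-b, \]
and $\VV(f)=Qf^2-(Qf)^2$. Note that $a=\tau\Delta_Xg$ and $b=\tau\Delta_Xh$. We have
\begin{equation}\label{eq:var}
2\Gamma(f)=\VV(f)+a^2,\qquad 4\Gamma_2(f)=Q\VV(f)-\VV(g)+2\VV(a)+\eta^2 .
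\end{equation}
To check the second identity at a point, subtract a constant so that $f$ vanishes there. Both sides then equal $Q^2f^2+2Qf^2-4Q(fg)+2g^2$.

The Leibniz rule gives $g^2=Q(g^2-2ga-2|\nabla g|^2)$. Since $f=g-a$, this yields the first of the identities
\[ \VV(f)=Q(2|\nabla g|^2+a^2),\quad\VV(g)=Q(2|\nabla h|^2+b^2),\quad\VV(a)=Q(2|\nabla b|^2+\eta^2). \]
The other two follow by replacing $f$ with $g$ and with $a$.

Apply (R2) with $\phi=Q\psi$ for all bounded $\psi\ge0$. We get
\[ Q|\nabla h|^2-|\nabla h|^2-2Q\langle\nabla h,\nabla b\rangle\ge Q\big(2\kappa|\nabla h|^2+\tfrac2Nb^2\big). \]
Since $g=h-b$, the left side is at most $W:=Q|\nabla g|^2-|\nabla h|^2$. With $H=Q^2|\nabla h|^2$ we obtain $QW-2\kappa H\ge\frac2NQ^2b^2$. Next, $Q\VV(f)-\VV(g)=2QW+Q\VV(a)$. So \eqref{eq:var} becomes $4\Gamma_2(f)=4\kappa H+\Sigma$, where
\[ \Sigma=2(QW-2\kappa H)+(Q^2+2Q)\big(2|\nabla b|^2+\eta^2\big)+\eta^2 \]
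is a sum of non-negative terms. Since $a=\eta+Q\eta+Q^2\eta+Q^2b$, the inequalities of Jensen and Cauchy--Schwarz give
\begin{equation}\label{eq:dim}
a^2\le\Big(1+\frac12+1+\frac N4\Big)\Sigma=\frac{N+10}4\,\Sigma .
\end{equation}

It remains to compare $H$ with $\Gamma(f)$. Consider the five quantities
\[ H,\qquad Q^2|\nabla g|^2,\qquad Q|\nabla h|^2,\qquad Q|\nabla g|^2,\qquad\Gamma(f). \]
As $h-g=b$, the square roots of the first and second differ by at most $\sqrt\Sigma$, and so do those of the third and fourth. The second and third differ by $|QW|\le\Sigma+2|\kappa|H$. The last two differ by $\frac12(\VV(a)+b^2+a^2)\le C\Sigma$. Hence $|\sqrt H-\sqrt{\Gamma(f)}|\le C\sqrt\Sigma+C\sqrt{\tau H}$. For small $\tau$ this implies
\[ |H-\Gamma(f)|\le C\sqrt\tau\,\Gamma(f)+C\Sigma/\sqrt\tau . \]
Therefore $4\Gamma_2(f)\ge(1-C\sqrt\tau)\Sigma+4(\kappa-C\tau^{3/2})\Gamma(f)$, and \eqref{eq:dim} completes the proof.
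\end{proof}

\subsection{Cutting off the kernel}

We now remove the very long and the very short jumps. Below, $R$ is any number between two fixed positive multiples of $\tau^{-1/4}$, so that $e^{-cR}=o(\tau)$.

\begin{prop}\label{prop:cut}
There is $r=r(\tau)>0$, with $r+\alpha(r)\le\tau^2$, such that the following holds. Let $B(x,R)\subset\Omega\subset B(x,1.1R)$. Let $k$ be a kernel with $0\le k\le Q$, such that $k(x,\cdot)=0$ outside $\Omega$ and
\[ k(y,z)\ge(1-r)Q(y,z)\qquad\text{if }y,z\in B(x,2R)\text{ and }r\le d(y,z)\le R. \]
Then $\BB_{k,\Omega}(f)\ge(2\kappa-o(\tau))\int k(x,y)f(y)^2dy$ for all bounded Borel $f$.
\end{prop}

\begin{proof}
Define
\begin{gather*}
\mu_1(y)=k(x,y),\qquad\Pi(y,z)=k(x,y)k(y,z)1_\Omega(z),\\
\mu_2(z)=\int\Pi(y,z)\,dy,\qquad\theta(y)=\int_\Omega k(y,z)\,dz\le1 .
\end{gather*}
We identify densities with measures, and put $\|f\|^2=\mu_1(f^2)+\mu_2(f^2)$. Then $\BB=\BB_{k,\Omega}$ is given by
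\begin{equation}\label{eq:Bexp}
\BB(f)=\mu_2(f^2)+\mu_1\big((4\theta-2)f^2\big)-4\Pi(f\otimes f)+(2-\tfrac4n)\mu_1(f)^2 .
\end{equation}
The inequality $(s-2t)^2\ge s^2/2-4t^2$ shows that
\begin{equation}\label{eq:garding}
\BB(f)\ge\tfrac12\mu_2(f^2)-6\mu_1(f^2).
\end{equation}
On $B(x,R/2)$ we have $\theta\ge1-r-\alpha(r)-Ce^{-R/4}=1-o(\tau)$. We shall choose radii $r_2$, $r_1<r_2/2$ and $r<r_1/2$ in this order, depending on $\tau$.

\emph{Step 1: $f$ vanishes outside $A=B(x,R/2)\setminus B(x,r_1)$.} Let bars denote the densities that belong to the pair $(Q,X)$. On $A$ we have $(1-r)\bar\mu_1\le\mu_1\le\bar\mu_1$. Also, $\bar\mu_1$ and $\bar\mu_2$ lie there between positive constants depending on $\tau$ and $r_1$. For $z\in A$ we estimate $\bar\mu_2(z)-\mu_2(z)\ge0$ according to the position of $y$.
\begin{itemize}
\item Points within $r$ of $x$ or of $z$ contribute at most $C(\tau,r_1)\alpha(r)$.
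\item Points farther than $R$ from $x$ or from $z$ contribute at most $CR^Ne^{-0.9R}/\vol(x,1)$. This is at most $Ce^{-R/4}\bar\mu_1(z)$. Both bounds follow from Lemma~\ref{lem:Q}(b).
\item The remaining points contribute at most $2r\bar\mu_2(z)$.
\end{itemize}
On $A\times A$, the row and column integrals of $\bar\Pi-\Pi\ge0$ are at most $C(\tau,r_1)(r+\alpha(r))$. So if $r$ is small enough, \eqref{eq:Bexp} and the Schur test give $|\BB(f)-\BB_{Q,X}(f)|\le o(\tau)\mu_1(f^2)$. The claim for $f$ follows from Proposition~\ref{prop:yosida}.

\emph{Step 2: $f$ vanishes outside $B(x,R/2)$.} Write $f=f'+f''$ with $f'=f1_A$. The difference $\Pi(f\otimes f)-\Pi(f'\otimes f')$ involves only pairs $(y,z)$ with $y$ or $z$ in $B(x,r_1)$. By Cauchy--Schwarz, the pairs with $z\in B(x,r_2)$ contribute at most $\alpha(r_2)^{1/2}\|f\|^2$. For the other pairs, $y\in B(x,r_1)$ and $k(y,z)\le C(\tau,r_2)k(x,z)$. They contribute at most
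\[ C(\tau,r_2)\,\mu_1(|f''|)\,\mu_1(|f|)\le C(\tau,r_2)\,\alpha(r_1)^{1/2}\|f\|^2 . \]
The same bound holds for $|\mu_1(f)^2-\mu_1(f')^2|$. Choosing $r_2$ and then $r_1$ small, we get
\[ \BB(f)\ge\BB(f')+\mu_1\big((f'')^2\big)-\tau^2\|f\|^2 . \]
By \eqref{eq:garding}, $\|f\|^2\le2\BB(f)+13\mu_1(f^2)$. So the claim follows from Step~1.

\emph{Step 3: general $f$.} For a small constant $\beta>0$ put
\[ \omega=\tfrac\pi2\min\big\{1,e^{\beta(d(x,\cdot)-R/2)}\big\},\qquad f_1=f\cos\omega,\qquad f_2=f\sin\omega . \]
Step 2 applies to $f_1$. By \eqref{eq:Bexp}, $\BB(f)-\BB(f_1)-\BB(f_2)$ is the integral of
\[ f(y)f(z)\big(1-\cos(\omega(y)-\omega(z))\big) \]
against $-4\Pi+(2-\frac4n)\mu_1\otimes\mu_1$. Since $\log\omega$ is $\beta$-Lipschitz,
\[ 1-\cos(\omega(y)-\omega(z))\le\omega(y)\omega(z)\big(e^{\beta d(y,z)}-1\big)^2\le C\beta^2\omega(y)\omega(z)e^{d(y,z)/4}. \]
Now use $\omega\le\frac\pi2\sin\omega$, Cauchy--Schwarz and the exponential moment in Lemma~\ref{lem:Q}(b). For $\mu_1\otimes\mu_1$ use also $d(y,z)\le d(x,y)+d(x,z)$. The integral is then at most $C\beta^2\|f_2\|^2$ in absolute value. Fix $\beta$ so that $C\beta^2\le1/4$.

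By Lemma~\ref{lem:Q}(c), $\mu_2\ge32\mu_1$ outside $B(x,R_0)$. Indeed, for $z\in\Omega$ the two steps occurring in that lemma have lengths between $0.1R_0$ and $R$, and outside $\Omega$ both densities vanish. Inside $B(x,R_0)$ we have $f_2^2\le Ce^{-\beta R}f^2$. So \eqref{eq:garding} gives
\[ \BB(f_2)-\tfrac14\|f_2\|^2\ge\mu_1(f_2^2)+\big(\tfrac14\mu_2-8\mu_1\big)(f_2^2)\ge\mu_1(f_2^2)-o(\tau)\mu_1(f^2). \]
Adding the estimate for $f_1$ proves the proposition.
\end{proof}

\subsection{Removing the weights}

\begin{prop}\label{prop:lift}
Let $G_0=(V_0,w)$ be a finite connected graph with at least two vertices, symmetric rational rates and no loops. Suppose that for all $f$
\[ \Gamma_2^\flat(f)\ge\tfrac1n(\Delta f)^2+\kappa_0\Gamma(f). \]
Then for every $\epsilon>0$ there are a simple regular graph $G$ on a finite set $V_0\times\mathbb A$ and an integer $\ell$ such that $G$, with rate $1/\ell$ on each edge, satisfies $CD(n+4+\epsilon,\kappa_0-\epsilon)$. On functions of the first coordinate, its Laplacian is that of $G_0$. Projection to $V_0$ changes graph distances by at most $2$.
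\end{prop}

\begin{proof}
In this proof constants may depend on $G_0$, $n$ and $\kappa_0$, and $\ell\to\infty$ through common denominators of the rates.

\emph{The graph.} Form a multigraph on $V_0$ with $\ell w(x,y)$ edges between $x$ and $y$, and $\ell\deg(x)$ loops at $x$. Let $E$ be the set of all its edges and loops. Put $s_e=-1$ for loops and $s_e=1$ otherwise. Let $\mathbb A=(\Z/2)^E$ and $D=|\mathbb A|$, so that $\ell^2=o(D)$. An element $e\in E$ with ends $x,y$ lifts to the matching that joins $(x,\zeta)$ to $(y,\zeta+e)$ for all $\zeta\in\mathbb A$.

To obtain $G$, put a complete graph on each fiber $\{x\}\times\mathbb A$, delete the lifts of the loops, and add the lifts of the other edges. This graph is simple and $(D-1)$-regular, and its fibers have diameter $2$. The last two claims are now clear.

Until the end of the proof we give the edges rate $1$. The adjacency matrix plus the identity equals $J+H$. Here $J$ is the all-ones matrix on each fiber, and $H$ is the sum of the matchings with signs $s_e$. The rows of $H$ sum to zero.

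\emph{An identity.} Write $f=\bar f+\phi$, where $\bar f$ is the mean over fibers. Let $\sigma_y^2$ be the mean of $\phi^2$ on the fiber over $y$. Fix a vertex $o$ over $x$, normalize $\bar f(x)=0$, and put $p=f(o)$. For $e$ incident to $x$, let $u_e$ be the vertex matched to $o$ by $e$, and let $y_e$ be its projection. Then
\[ \Delta f(o)=\xi-Dp,\qquad\text{where }\xi=\sum_{e\ni x}s_e\big(f(u_e)-f(o)\big). \]
Let $\vartheta_e\ge0$ be the mean over $\zeta$ of $(\phi(y_e,\zeta+e)-2\phi(x,\zeta))^2$. Formula \eqref{eq:g2} with rates $J+H$ gives
\begin{align}
4\Gamma_2(f)(o)={}&D^2(3\sigma_x^2+p^2)+D\sum_{e\ni x}s_e\big[2(\phi(u_e)-p)^2+\sigma_{y_e}^2+\vartheta_e\big]\nonumber\\
&+\sum_{u,v}H(o,u)H(u,v)\big(f(v)-2f(u)+f(o)\big)^2+2\xi^2 .\label{eq:liftid}
\end{align}
Indeed, the terms containing only $J$ add up to $D^2[(5\sigma_x^2+p^2)-2(\sigma_x^2+p^2)+2p^2]$. With $t=\bar f(y_e)$ and $t'=\phi(u_e)$, the mixed terms belonging to $e$ are $Ds_e$ times
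\[ (t+p)^2+\vartheta_e+(t+2t'-p)^2+\sigma_{y_e}^2-2(t+t'-p)^2-4p(t+t'-p). \]
This equals $2(t'-p)^2+\sigma_{y_e}^2+\vartheta_e+2p^2$. The last summand drops out because $\sum_{e\ni x}s_e=0$.

\emph{The first line of \eqref{eq:liftid}.} Define
\[ \EE=\ell D(p^2+\sigma_x^2)+\ell\sum_{e\ni x}\phi(u_e)^2+D\sum_{y\sim x}\sigma_y^2 . \]
For a loop the bracket in \eqref{eq:liftid} is at most $\frac52\phi(u_e)^2+10p^2+10\sigma_x^2$. The sum of $\phi(u_e)^2$ over the loops is at most $D\sigma_x^2$. So the first line is at least
\[ D^2\big(\tfrac12\sigma_x^2+p^2\big)-C\ell D(\sigma_x^2+p^2)+2D\sum_{s_e=1}(\phi(u_e)-p)^2+c\ell D\sum_{y\sim x}\sigma_y^2 . \]
Since $\ell^2=o(D)$, this is at least $(1-o(1))D^2p^2+c\ell\EE$.

\emph{The second line of \eqref{eq:liftid}.} A path whose endpoint $v$ lies neither over $x$ nor over a neighbor of $x$ uses no loop. Its term is non-negative, and we discard it. Write $\sum'$ for the sum over the remaining paths, and put
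\begin{align*}
\Psi(f)={}&{\sum}'H(o,u)H(u,v)\big(f(v)-2f(u)+f(o)\big)^2+(2-\tfrac4n)\xi^2\\
&-2\kappa_0\ell\sum_{e\ni x}s_e\big(f(u_e)-f(o)\big)^2 .
\end{align*}
For the function $\bar f$, the paths with exactly one loop reproduce the second sum in \eqref{eq:g2} for $G_0$, multiplied by $\ell^2$. So our hypothesis says exactly that $\Psi(\bar f)\ge0$.

The form $\Psi$ is a linear combination of squares. Let $|\Psi|$ be the form obtained by taking the absolute values of the coefficients. Let $\gamma$ be the value of $\Gamma(\bar f)(x)$ in $G_0$. Only $x$ and its neighbors occur in $\Psi(\bar f)$, so $|\Psi|(\bar f)\le C\ell^2\gamma$.

We also have $|\Psi|(\phi)\le C\EE$. The point is that a path $e,e'$ from $o$ changes the second coordinate by $e+e'$. So each $v\ne o$ is the endpoint of at most two paths, and
\[ {\sum}'|H(o,u)H(u,v)|\,\phi(v)^2\le C\ell p^2+2D\sigma_x^2+2D\sum_{y\sim x}\sigma_y^2 . \]
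The terms coming from $\phi(u)$ and $\phi(o)$ are at most $C\ell\sum_e\phi(u_e)^2+C\ell^2p^2$. By Cauchy--Schwarz,
\[ \Psi(f)\ge-C\ell\sqrt{\gamma\EE}-C\EE\ge-\ell^{3/2}\gamma-C\sqrt\ell\,\EE . \]

\emph{Conclusion.} We have
\begin{gather*}
2\Gamma(f)(o)=D(\sigma_x^2+p^2)+\sum_{e\ni x}s_e(f(u_e)-p)^2,\\
\ell\gamma=\tfrac12\sum_{s_e=1}\bar f(y_e)^2\le2\Gamma(f)(o)+C\EE/\ell .
\end{gather*}
For large $\ell$, the term $c\ell\EE$ absorbs all errors of size $C\sqrt\ell\,\EE$. We are left with
\[ 4\Gamma_2(f)(o)\ge(1-o(1))D^2p^2+\tfrac4n\xi^2+(4\kappa_0\ell-2\sqrt\ell)\,\Gamma(f)(o). \]
The first two terms add up to at least $4(\xi-Dp)^2/(n+4+o(1))$. Dividing the rates by $\ell$ finishes the proof.
\end{proof}

\subsection{Construction of the graphs}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We first note that $X$ has finite Borel partitions into cells of equal measure and arbitrarily small diameter. Start with any finite partition into small sets of positive measure. Choose a rooted spanning tree of the graph that joins two sets when their closures meet. Let $i$ be a large integer. Going from the leaves to the root, cut each set, together with the remainders of its children, into pieces of measure $1/i$. Use up those remainders first, and pass what is left to the parent. Nothing is left at the root.

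Fix $\tau$, and let $r$ be given by Proposition~\ref{prop:cut}. Take such a partition, with diameters much smaller than $r$, and choose a point $x_A$ in each cell $A$. Call distinct cells $A,A'$ adjacent if
\[ d(x_A,x_{A'})\le\tau^{-1/4}\min\{\lambda(x_A),\lambda(x_{A'})\}. \]
For adjacent cells, let $k$ be a rational constant on $A\times A'$, lying between $(1-r/2)\inf_{A\times A'}Q$ and $\inf_{A\times A'}Q$. Choose these constants symmetrically, and let $k=0$ elsewhere.

The kernel $Q$ is uniformly continuous away from the diagonal. The function $\lambda$ varies by $o(1)$ over distances $O(\tau^{-1/4})$. So if the partition is fine enough, Proposition~\ref{prop:cut} applies at $x=x_A$. Here $R=0.95\,\tau^{-1/4}\lambda(x_A)$, and $\Omega$ is the union of $A$ and its neighbors.

Let $G_0$ be the graph of cells with rates $w(A,A')=k(x_A,x_{A'})m(A')$. These rates are symmetric and rational, and $\deg\le1$. Let $f$ be constant on cells and vanish on $A$. Comparison with \eqref{eq:g2} gives
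\[ 4\Gamma_2^\flat(f)(A)-\tfrac4n(\Delta f(A))^2\ge\BB_{k,\Omega}(f)\ge4(\kappa-o(\tau))\,\Gamma(f)(A). \]
Apply Proposition~\ref{prop:lift} with $\epsilon=\tau^2$, divide the rates by $\tau$, and map the fiber over $A$ to $x_A$. Along a sequence $\tau_j\to0$ we obtain regular graphs satisfying $CD(N+15,K-o(1))$. This is (i).

For (ii), note that $\int(Q-k)(x_A,y)\,dy=o(\tau)$, and that a Lipschitz function oscillates by $o(\tau)$ on each cell. So the Laplacian of $G_0$, applied to $A\mapsto f(x_A)$, equals
\[ (Qf-f)(x_A)+o(\tau)=\tau\,Q(\Delta_Xf)(x_A)+o(\tau)=\tau\Delta_Xf(x_A)+o(\tau). \]
The last step uses Lemma~\ref{lem:Q}(b) and the uniform continuity of $\Delta_Xf$.

For (iii), we return to the original metric and put $\delta=\tau^{1/4}$. The measures converge because the cells have equal measure and the fibers have equal size. Adjacent cells are at $d_\lambda$-distance at most $(1+o(1))\delta$. Conversely, points at $d_\lambda$-distance at most $(1-o(1))\delta$ lie in equal or adjacent cells. Since $d_\lambda$ is a length metric, $\delta$ times the graph distance of $G_0$ converges uniformly to $d_\lambda$. Passing to $G$ changes this by at most $2\delta$.
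\end{proof}

\begin{remark}
We do not claim that $15$ is the best constant, nor that these graphs satisfy $CDE$. Their degrees are very large.
\end{remark}

\section{Examples and applications}\label{sec:app}

\subsection{Manifolds with and without good meshes}

Closed flat manifolds are integral affine, by Bieberbach's theorem. So are the mapping tori of matrices in $GL(N-1,\Z)$, which include three-manifolds with Nil and Sol geometry. By Theorem~\ref{thm:A}, every Riemannian metric on these manifolds has a discretization of bounded geometry that satisfies a uniform $CD(n,K)$ inequality. Many familiar manifolds have none.

\begin{corollary}\label{cor:no}
Suppose that $M$ has finite fundamental group or non-zero Euler characteristic. Then for every discretization of bounded geometry there is $c>0$ such that, for all large $j$, the graph $G_j$ violates $CD(\infty,-ch_j^{-2})$. It also violates $CDE(n,-ch_j^{-2})$ for every $n$.
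\end{corollary}

\begin{proof}
Otherwise a subsequence satisfies (ii) of Theorem~\ref{thm:A}, and $M$ is integral affine. The developing map is a local diffeomorphism from the universal cover to $\R^N$. So that cover is not compact, and $\pi_1(M)$ is infinite. By Klingler's theorem \cite{Kli}, a closed affine manifold with a parallel volume form has Euler characteristic zero. This applies to the orientation cover of $M$.
\end{proof}

By Myers' theorem, this covers every closed manifold of positive Ricci curvature. Hence the curvature term in the gradient estimate of \cite{B} necessarily diverges along every discretization of bounded geometry of such a manifold. By Theorem~\ref{thm:B}, the same manifold is a limit of regular graphs of growing degree with positive curvature and dimension $N+15$.

\subsection{Volume doubling depends on the degree}

M\"unch \cite{Mun} showed, using weighted graphs on three vertices, that the doubling constant at radius one is not controlled by the dimension. This failure persists without weights and at arbitrarily large radii. For a regular graph, $CD(n,0)$ does not depend on how the Laplacian is normalized.

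\begin{corollary}\label{cor:doubling}
Every Riemannian metric on $S^2$ is a Gromov--Hausdorff limit of finite simple regular graphs that satisfy $CD(17,0)$, with their graph distances rescaled. Moreover, for all $C$ and $r_0$ there are such a graph, a vertex $x$ and a radius $r\ge r_0$ with $|B(x,2r)|>C\,|B(x,r)|$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:B} to the unit sphere, so that $K=1$ and $N=2$. By uniformization, every Riemannian metric on $S^2$ is isometric to some $d_\lambda$. This proves the first claim.

For the second, let $\epsilon$ be small. Choose $\lambda\ge\epsilon$ equal to $\epsilon$ on the polar cap of radius $\epsilon$, and equal to $10$ outside the cap of radius $1.1\epsilon$. Every point is at $d_\lambda$-distance less than $1.5$ from the pole. The $d_\lambda$-ball of radius $0.8$ about the pole is the cap of radius $0.8\epsilon$. Take $r=\lfloor0.8/\delta_j\rfloor$ and vertices $x$ converging to the pole. For large $j$, the ball $B(x,2r)$ is the whole graph, while $|B(x,r)|\le\epsilon^2|V_j|$.
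\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BakEm} D.~Bakry and M.~\'Emery, Diffusions hypercontractives, \emph{S\'eminaire de probabilit\'es XIX}, Lecture Notes in Math.\ 1123, Springer, 1985.
\bibitem{B} F.~Bauer, P.~Horn, Y.~Lin, G.~Lippner, D.~Mangoubi and S.-T.~Yau, Li--Yau inequality on graphs, \emph{J. Differential Geom.} 99 (2015); arXiv:1306.2561.
\bibitem{BIK} D.~Burago, S.~Ivanov and Y.~Kurylev, A graph discretization of the Laplace--Beltrami operator, \emph{J. Spectr. Theory} 4 (2014).
\bibitem{CFKS} H.~Cycon, R.~Froese, W.~Kirsch and B.~Simon, \emph{Schr\"odinger Operators}, Springer, 1987.
\bibitem{DLZ} Y.~Ding, S.~Liu and C.~Zhou, Wang's log-Harnack inequality for Markov chains and its applications, arXiv:2611.02010.
\bibitem{EKS} M.~Erbar, K.~Kuwada and K.-T.~Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, \emph{Invent. Math.} 201 (2015).
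\bibitem{GTW} N.~Garc\'ia Trillos and M.~Weber, Continuum limits of Ollivier's Ricci curvature on data clouds: pointwise consistency and global lower bounds, arXiv:2307.02378.
\bibitem{Gold} W.~Goldman, \emph{Geometric Structures on Manifolds}, Amer. Math. Soc., 2022.
\bibitem{GHH} Q.~Guo, X.~Huang and Y.~C.~Huang, Nonnegative Bakry--\'Emery curvature on bounded-degree graphs implies volume doubling and Poincar\'e inequalities, arXiv:2607.15522.
\bibitem{HM} M.~Hehl and F.~M\"unch, Betti number estimates for non-negatively curved graphs, arXiv:2503.11222.
\bibitem{vdH} P.~van der Hoorn, W.~Cunningham, G.~Lippner, C.~Trugenberger and D.~Krioukov, Ollivier--Ricci curvature convergence in random geometric graphs, arXiv:2008.01209.
\bibitem{HLLY} P.~Horn, Y.~Lin, S.~Liu and S.-T.~Yau, Volume doubling, Poincar\'e inequality and Gaussian heat kernel estimate for non-negatively curved graphs, \emph{J. Reine Angew. Math.} 757 (2019).
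\bibitem{JLZ} R.~Jiang, H.~Li and H.~Zhang, Heat kernel bounds on metric measure spaces and some applications, \emph{Potential Anal.} 44 (2016).
\bibitem{JM} M.~Junge and T.~Mei, Noncommutative Riesz transforms: a probabilistic approach, \emph{Amer. J. Math.} 132 (2010).
\bibitem{Kle} D.~Kleinecke, On operator commutators, \emph{Proc. Amer. Math. Soc.} 8 (1957).
\bibitem{Kli} B.~Klingler, Chern's conjecture for special affine manifolds, \emph{Ann. of Math.} 186 (2017).
\bibitem{LiYau} P.~Li and S.-T.~Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986).
\bibitem{LinYau} Y.~Lin and S.-T.~Yau, Ricci curvature and eigenvalue estimate on locally finite graphs, \emph{Math. Res. Lett.} 17 (2010).
\bibitem{MW} T.~Motzkin and W.~Wasow, On the approximation of linear elliptic differential equations by difference equations with positive coefficients, \emph{J. Math. Physics} 31 (1953).
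\bibitem{Mun} F.~M\"unch, Li--Yau inequality under $CD(0,n)$ on graphs, arXiv:1909.10242.
\bibitem{RP} E.~Russ and H.~Pajot, Infinite graphs satisfying the Bakry--\'Emery curvature condition $CD(0,n)$: the modified heat equation and applications to geometric analysis, arXiv:2507.19235.
\bibitem{SWZ} A.~Spener, F.~Weber and R.~Zacher, The fractional Laplacian has infinite dimension, \emph{Comm. Partial Differential Equations} 45 (2020).
\bibitem{Stu} K.-T.~Sturm, On the geometry of metric measure spaces II, \emph{Acta Math.} 196 (2006).
\end{thebibliography}

\end{document}
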